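\documentclass[a4paper,twoside,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Belyi's theorem with odd ramification.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective curve over $\Qb$ and let $N$ be a positive integer. We prove that there is a finite morphism $X\to\PP^1$, branched only over $0,1,\infty$, whose ramification indices are all congruent to $1$ modulo $N$. So any finite set of primes, including $2$, can be excluded from the ramification indices in Belyi's theorem. Moreover, every theta characteristic of $X$ comes from a Belyi map with odd ramification.
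\end{abstract}

\section{Introduction.}

Let $X$ be a smooth, connected, projective complex curve. A {\it Belyi map} on $X$ is a finite morphism $f\colon X\to\PP^1$ which is unramified outside the fibres over $0,1,\infty$. Such a map exists if and only if $X$ can be defined over the field $\Qb$ of algebraic numbers, see \cite{Belyi1}. The ramification indices of $f$ determine the triangle groups which uniformize $X$ through $f$, and it is a basic problem to decide which restrictions can be imposed on them. Bogomolov and Tschinkel, and then Bogomolov and Qian, studied the primes dividing these indices in connection with unramified correspondences, see \cite{BT} and \cite{BQ}.

In characteristic $p$, the natural requirement is that no index be divisible by $p$. Every curve over $\overline{\bf F}_p$ has a Belyi map of this kind. The difficult case is $p=2$, where all the indices must be odd: it was solved by Sugiyama and Yasuda, see \cite{SY} and also \cite{KLW}. Their maps lift to characteristic zero, but one cannot choose the lifted curve.

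In characteristic zero, a map $f$ with odd indices defines the theta characteristic $\frac12\dv(df)$, see \cite{Serre} and \cite{Fried}. Artebani and Pirola constructed such maps on every curve, with many branch points, see \cite{AP}. Belyi's algorithm does not reduce the number of these points while keeping the indices odd. Indeed, it makes a branch point rational by applying its minimal polynomial, which in general has ramification points of index $2$, and an even index survives every later composition.

We show that the prime $2$ can nevertheless be avoided, together with any finite set of other primes. More precisely:

\begin{main}
Let $X$ be a smooth, connected, projective curve over $\Qb$ and let $N\geq1$ be an integer. Then $X$ has a Belyi map whose ramification indices are all congruent to $1$ modulo $N$.
\end{main}

As far as we know, this is new already for $N=2$. It rests on the following statement about the line:

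\begin{main}
Let $S\subset\PP^1(\Qb)$ be a finite set and let $N\geq1$ be an integer. Then there is a Belyi map $\varphi\in\Qb(x)$, with all ramification indices congruent to $1$ modulo $N$, such that $\varphi(S)\subset\{0,1,\infty\}$.
\end{main}

Here is an outline of the proof. For sets of rational numbers, theorem 2 follows from a variant of Belyi's second construction \cite{Belyi2}, see 2.2. To pass from a field $K$ to a larger one, we send algebraic points to $\infty$ by a primitive of a form
$$\frac{g(x)^N}{R(x)^2}\,dx,$$
where all the roots of $g$ lie in $K$. The exactness of this form is a linear condition on the {\it multiplicities} of the roots of $g$, and it satisfies a local-global principle, see 3.3. We then take $K$ maximal among the fields for which theorem 2 holds, and we prove that its localizations are algebraically closed, see sec.~4. The main obstacle comes from the ramified quadratic extensions of $2$-adic fields. We treat directly only those which are very slightly ramified, and we show that this is enough. Theorem 1 follows by composition with a suitable function on $X$, see 5.1 and 5.2.

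We end with applications to theta characteristics and triangle groups, see 5.3.

\section{Preliminaries.}

Replacing $N$ by $2N$, we assume from now on that $N$ is even.

\subsection{Admissible maps}

A finite morphism $f$ of smooth projective curves over $\Qb$ is {\it admissible} if all its ramification indices are congruent to $1$ modulo $N$. A composition of admissible maps is admissible. We write $\Br(f)$ for the set of branch points of $f$.

A finite set $S\subset\PP^1(\Qb)$ is {\it contractible} if there is an admissible $\varphi\in\Qb(x)$ with $\varphi(S)\cup\Br(\varphi)\subset\{0,1,\infty\}$. Since $\Br(\varphi\circ\psi)=\varphi(\Br(\psi))\cup\Br(\varphi)$, the set $S$ is contractible as soon as $\psi(S)\cup\Br(\psi)$ is contractible for some admissible $\psi$.

\begin{defi}
A subfield $K\subset\Qb$ is {\em good} if every finite subset of $\PP^1(K)$ is contractible. A number $\beta\in\Qb$ {\em descends to $K$} if there is an admissible $\psi\in K(x)$ such that $\psi(\beta)$ and all the points of $\Br(\psi)$ belong to $\PP^1(K)$.
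\end{defi}

Theorem 2 says that $\Qb$ is good.

\begin{lem}\label{step}
Let $K\subset L\subset\Qb$ be fields. If $K$ is good and every element of $L$ descends to $K$, then $L$ is good.
\end{lem}

\begin{proof}
Let $S\subset\PP^1(L)$ be finite. We use induction on the number of points of $S$ outside $\PP^1(K)$. If there are none, $S$ is contractible. Otherwise let $\beta$ be one of them, and let $\psi$ be as in the definition. The set $\psi(S)\cup\Br(\psi)$ is contained in $\PP^1(L)$ and has fewer points outside $\PP^1(K)$.
\end{proof}

\subsection{Rational points}

We use the functions of \cite{Belyi2}. To control their exponents, we add a close companion to each of the given points.

\begin{prop}\label{rational}
The field $\Q$ is good.
\end{prop}

\begin{proof}
It is enough to contract $\{a_1,\dots,a_n,\infty\}$, where the $a_i\in\Q$ are distinct and $n\equiv1 \pmod N$. Set
$$\pi_i=\prod_{j\neq i}(a_i-a_j),\qquad P_t(x)=\prod_{i=1}^n(x-a_i)(x-a_i-t\pi_i^{-2}).$$
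For each of the $2n$ roots $\lambda$ of $P_t$, the quantity $\rho_\lambda=t/P_t'(\lambda)$ is a rational function of $t$, regular at $t=0$. Its value $\epsilon_\lambda$ at $t=0$ is $-1$ for $\lambda=a_i$, and $+1$ for $\lambda=a_i+t\pi_i^{-2}$.

Choose $t\in\Q^*$ small enough in $\R$ and in $\Q_p$ for all $p\mid N$. Then the roots are distinct, and each $\epsilon_\lambda\rho_\lambda$ is positive and lies in $1+N\Z_p$ for all $p\mid N$. The denominators of the $\rho_\lambda$ are prime to $N$, so they have a common multiple $c>0$ with $c\equiv1\pmod N$. The integers $r_\lambda=c\rho_\lambda$ satisfy $|r_\lambda|\equiv1\pmod N$.

Let $\varphi=\prod_\lambda(x-\lambda)^{r_\lambda}$. By partial fractions,
$$\frac{d\varphi}{\varphi}=\frac{ct\,dx}{P_t(x)}.$$
Hence $\sum r_\lambda=0$ and $\varphi(\infty)=1$. The map $\varphi$ sends $\lambda$ to $0$ or $\infty$ with index $|r_\lambda|$, it has index $2n-1\equiv 1\pmod N$ at $\infty$, and it is unramified elsewhere.
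\end{proof}

\subsection{Localizations}

Let $p$ be a prime or $\infty$, with $\Q_\infty=\R$ and $\Qb_\infty=\C$. For a field $K\subset\Qb$, we denote by $\Sigma_p(K)$ the set of embeddings $\sigma\colon K\to\Qb_p$, and by $K_\sigma$ the compositum of $\Q_p$ and $\sigma(K)$. So $K_\sigma$ is the union of the local fields $k_\sigma$, where $k$ runs over the number fields contained in $K$. A polynomial {\it splits} over a field if it is a product of linear factors over that field. We write $\nu$ for the valuation of $\Qb_2$ with $\nu(2)=1$.

The set $\Sigma_p(K)$ is the inverse limit of the finite sets $\Sigma_p(k)$, hence it is compact. We will use this as follows. Consider a property of pairs $(k,\sigma)$ which depends only on $k$ and $\sigma_{|k}$, and which persists when $k$ is enlarged. If every $\sigma\in\Sigma_p(K)$ has the property for some $k$, then a single $k$ works for all $\sigma$.

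\begin{lem}\label{prescribe}
Let $p$ be a prime, let $\sigma_0\in\Sigma_p(K)$, and let $P_0\in K_{\sigma_0}[x]$ be monic and irreducible of degree $d$. There is a field extension $L$ of $K$, of degree $d$, such that for every $\sigma\in\Sigma_2(K)\cup\Sigma_\infty(K)$ one of the following holds:
\begin{enumerate}
\item[(a)] $L\otimes_{K,\sigma}K_\sigma\simeq K_\sigma^d$;
\item[(b)] $p=2$, $\sigma\in\Sigma_2(K)$ and $L\otimes_{K,\sigma}K_\sigma\simeq K_\sigma[x]/(P_1)$, where $P_1\in K_\sigma[x]$ is conjugate to $P_0$ over $\Q_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a number field $k\subset K$ such that $P_0\in k_{\sigma_0}[x]$, and let $v_0$ be the place of $k$ defined by $\sigma_0$. By weak approximation and Krasner's lemma, there is a monic $P\in k[x]$ of degree $d$ which defines the same extension of $k_{v_0}$ as $P_0$, and which splits at every place $v\neq v_0$ above $2$ or $\infty$. Then $\sigma_0P$ is irreducible over $K_{\sigma_0}$, so $L=K[x]/(P)$ is a field. We are in case (b) if $\sigma$ induces $v_0$, and in case (a) otherwise.
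\end{proof}

In case (a), if $P$ is the minimal polynomial over $K$ of any element of $L$, then $\sigma P$ splits over $K_\sigma$.

\section{Balanced polynomials.}

Let $F$ be a field of characteristic zero and let $P\in F[x]$ be monic and separable. In the algebra $E_P=F[x]/(P)$ we consider the elements
$$\tau_P=\frac{P''}{2P'},\qquad e_b=\frac1{x-b}\quad(b\in F,\ P(b)\neq0).$$
The value of $\tau_P$ at a root $\alpha$ of $P$ is
\begin{equation}\label{tau}
\tau_P(\alpha)=\sum_{\alpha'\neq\alpha}\frac1{\alpha-\alpha'},
\end{equation}
where $\alpha'$ runs over the other roots. If $g\in F[x]$ is prime to $P$, then
\begin{equation}\label{res}
\operatorname{Res}_\alpha\frac{g^N\,dx}{P^2}=\frac{g(\alpha)^N}{P'(\alpha)^2}\left(N\frac{g'(\alpha)}{g(\alpha)}-2\tau_P(\alpha)\right).
\end{equation}
So for $g=\prod(x-b)^{m_b}$, the form $g^NP^{-2}dx$ is exact if and only if $N\sum m_be_b=2\tau_P$. These are equilibrium equations of the type studied by Stieltjes \cite{Stieltjes}. For us $P$ is given, while the points $b$ and the weights $m_b$ are unknown.

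\subsection{The local condition}

\begin{defi}
Let $F$ be an algebraic extension of $\Q_p$, with $p$ prime, and let $P\in F[x]$ be monic and separable. Let $M(P,F)\subset E_P$ be the $\Z_p$-module generated by the $e_b$. We say that $P$ is {\em balanced over $F$} if $\tau_P\in M(P,F)$.
\end{defi}

A balanced polynomial remains balanced over any algebraic extension of $F$. It is also balanced over some subfield of $F$ which is finite over $\Q_p$.

Assume that $F$ is finite over $\Q_p$, where we allow $p=\infty$. Every $\Q_p$-linear form on $E_P$ can be written $\ell(y)=\Tr_{E_P/\Q_p}(wy)$ with $w\in E_P$, and then
\begin{equation}\label{dual}
\ell(e_b)=\Tr_{F/\Q_p}h_w(b),\qquad h_w(z)=\sum_{P(\alpha)=0}\frac{w(\alpha)}{\alpha-z}\in F(z).
\end{equation}
Suppose that $w(\alpha)\neq0$ for some root $\alpha\in F$. Then $h_w$ has a simple pole at $\alpha$, so by the inverse function theorem it takes on $F$ every sufficiently large value. In this case the numbers $\ell(e_b)$ are unbounded, and for $p=\infty$ they take both signs.

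\begin{lem}\label{local}
Let $F$ be a finite extension of $\Q_p$, with $p$ prime.
\begin{enumerate}
\item[(a)] $M(P,F)$ is open, hence closed, in $E_P$.
\item[(b)] Let $Q$ be monic and split over $F$, with $PQ$ separable. Under the identification $E_{PQ}=E_P\times E_Q$ we have $M(PQ,F)=M(P,F)\times E_Q$. In particular $Q$ is balanced, and $PQ$ is balanced if $P$ is.
\item[(c)] The balanced polynomials form an open subset of the space of monic polynomials of given degree.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $w\neq0$, the function $h_w$ is not constant, so its image contains a non-empty open subset of $F$. By (\ref{dual}), no non-zero linear form vanishes on all the $e_b$. So they span $E_P$ over $\Q_p$, and $M(P,F)$ contains a lattice.

(b) By (a) and Pontryagin duality, $M(PQ,F)$ is the set of $y$ such that $\ell(y)\in\Z_p$ for every linear form $\ell$ which sends all the $e_b$ into $\Z_p$. As we have just seen, such a form vanishes on $0\times E_Q$. So $M(PQ,F)$ contains $0\times E_Q$. Its projection to $E_P$ is the open submodule generated by the $e_b$ with $P(b)Q(b)\neq0$, which equals $M(P,F)$ by continuity. The last assertions follow by taking $P=1$, and from (\ref{tau}), which shows that the image of $\tau_{PQ}$ in $E_P$ is
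\begin{equation}\label{product}
\tau_P+\sum_{Q(c)=0}e_c.
\end{equation}

(c) Let $P$ be balanced. Choose $b_1,\dots,b_r$ such that the $e_{b_i}$ generate a lattice $\Lambda$ containing $\tau_P$. In the basis $1,x,x^2,\dots$, the vectors $e_{b_i}$ and $\tau_P$ depend continuously on $P$. A small change of $P$ modifies them by elements of $p\Lambda$. By Nakayama's lemma the new $e_{b_i}$ still generate $\Lambda$, and $\Lambda$ contains the new $\tau_P$.
\end{proof}

\begin{lem}\label{moebius}
Let $F$ be algebraic over $\Q_p$, with $p$ prime, and let $P,\tilde P\in F[x]$ be monic and separable. Assume that some $\gamma\in PGL_2(F)$ maps the set of roots of $P$ onto that of $\tilde P$. If $P$ is balanced over $F$, so is $\tilde P$.
\end{lem}

\begin{proof}
There are weights $m_b\in\Z_p$, for $b\in\PP^1(F)$, almost all zero and zero at the roots of $P$, such that
$$\sum_b\frac{m_b}{\alpha-b}=\sum_{\alpha'\neq\alpha}\frac1{\alpha-\alpha'}$$
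for every root $\alpha$. Here $1/\infty=0$, so we are free to choose $m_\infty$ in such a way that $\sum m_b=\deg P-1$. For all $z\neq\alpha$ in $\PP^1$ we have
$$\frac{\gamma'(\alpha)}{\gamma(\alpha)-\gamma(z)}=\frac1{\alpha-z}+\frac{\gamma''(\alpha)}{2\gamma'(\alpha)}.$$
The last term does not depend on $z$, and the two sides of our relation have the same total weight. So the relation remains true when all the points are replaced by their images under $\gamma$.
\end{proof}

\subsection{Two sources of balanced polynomials}

The first one comes from the parity argument of Mestre \cite{Mestre}.

\begin{lem}\label{odd}
Let $F$ be a field of characteristic zero and let $P\in F[x]$ be monic and irreducible of odd degree $d$. There is a non-zero $g\in F[x]$, of degree less than $d$, such that $\tau_P=g'/g$ in $E_P$.
\end{lem}

\begin{proof}
Consider the linear map $g\mapsto g'-\tau_Pg$, from polynomials of degree less than $d$ to $E_P$. Over $\overline F$ write $g/P=\sum c_j/(x-\alpha_j)$. Computing in two ways the constant term of the Laurent expansion at $\alpha_i$, we find
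$$\frac{g'(\alpha_i)-\tau_P(\alpha_i)g(\alpha_i)}{P'(\alpha_i)}=\sum_{j\neq i}\frac{c_j}{\alpha_i-\alpha_j}.$$
The matrix on the right is skew-symmetric of odd size, hence singular. So our map has a non-zero kernel over $\overline F$, and therefore over $F$. A non-zero element $g$ of the kernel is invertible in the field $E_P$.
\end{proof}

The second one concerns square roots in residue characteristic $2$.

\begin{lem}\label{quartic}
Let $F$ be algebraic over $\Q_2$. Let $a=1+4c$, where $c\in F$ and $-\frac1{12}<\nu(c)<0$. Then $P=(x^2-a)(x^2-5a)$ is balanced over $F$.
\end{lem}

\begin{proof}
We can assume that $F$ is finite over $\Q_2$. By (\ref{tau}), $\tau_P$ is equal to $0$ modulo $x^2-a$, and to $3x/(5a)$ modulo $x^2-5a$. For $b\in F$ with $P(b)\neq0$, put
$$z(b)=\frac{5a-b^2}{a-b^2}.$$
The element $e_b+e_{-b}=2x/(x^2-b^2)$ is equal to
$$\frac{x}{2a}\,(z(b)-1)\ \text{ modulo } x^2-a,\qquad \frac{x}{2a}\left(1-\frac1{z(b)}\right)\ \text{ modulo } x^2-5a.$$
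So it is enough to find integers $m_i$ and values $z_i$ of the function $z$ such that
\begin{equation}\label{two}
\sum m_i(z_i-1)=0,\qquad\sum m_i\left(1-\frac1{z_i}\right)=\frac65.
\end{equation}

Set $\eta=-\nu(c)$ and $D=\{1+c^{-1}+y\colon y\in F,\ \nu(y)>2\eta\}$. We claim that every element $1+w$ of $D$ is a value of $z$. The equation $z(b)=1+w$ reads
$$b^2=a\left(1-\frac4w\right)=1+4\left(c-\frac1w-\frac{4c}w\right).$$
Here $w=c^{-1}+y$ has valuation $\eta$, so $\nu(c-1/w)=\nu(cy/w)=\nu(y)-2\eta>0$ and $\nu(4c/w)=2-2\eta>0$. By Hensel's lemma, $1+4u$ is a square whenever $\nu(u)>0$. This proves the claim.

Now take $z_1=1+c^{-1}$ and $z_2=z_1+c^{-3}$, which are units belonging to $D$, and set
$$\psi(h)=\frac1{z_1}-\frac1{z_1+h}-\frac1{z_2}+\frac1{z_2+h}.$$
Both $z_2-z_1$ and $z_2+z_1$ have valuation $3\eta$. Hence $\psi'(0)=z_1^{-2}-z_2^{-2}$ has valuation $6\eta$. The polynomial
$$T(h)=\left(\psi(h)-\tfrac65\right)(z_1+h)(z_2+h)$$
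has integral coefficients, with $\nu(T(0))=1$ and $\nu(T'(0))=6\eta$. Since $12\eta<1$, Hensel's lemma gives a root $h\in F$ with $\nu(h)=1-6\eta>2\eta$. The four points $z_1+h$, $z_1$, $z_2+h$, $z_2$ lie in $D$, and with the weights $1,-1,-1,1$ they satisfy (\ref{two}).
\end{proof}

\noindent{\bf Remark:} An auxiliary factor is really needed. Let $F$ be finite over $\Q_2$ and let $F(\alpha)$, with $\alpha^2=a$, be a ramified quadratic extension. The element $(\alpha+b)/(\alpha-b)$ has norm $1$, so its residue class is $1$. Therefore $2\alpha e_b=1+(\alpha+b)/(\alpha-b)$ lies in the maximal ideal for all $b$, whereas $2\alpha\tau_{x^2-a}=1$. So $x^2-a$ is not balanced.

\subsection{From local to global}

\begin{lem}\label{monoid}
Let $k$ be a number field and let $R\in k[x]$ be monic and separable. Let $\Gamma\subset E_R$ be the set of all finite sums, with repetitions allowed, of elements $e_b$ with $b\in k$.
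\begin{enumerate}
\item[(a)] $\Gamma$ spans $E_R$ over $\Q$.
\item[(b)] Assume that $R$ splits at every archimedean place of $k$. Then $\Gamma$ is a group, and it contains every $u\in E_R$ whose image lies in $M(R,k_v)$ for all finite places $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be a prime or $\infty$, so that $E_R\otimes\Q_p=\prod_{v|p}k_v[x]/(R)$. By weak approximation, we can choose $b\in k$ close to a given element at one place $v\mid p$, and very large at the other places above $p$. Hence the closure of $\Gamma$ in $E_R\otimes\Q_p$ contains all the elements
\begin{equation}\label{single}
(0,\dots,0,e_b,0,\dots,0),\qquad b\in k_v,\ R(b)\neq0.
\end{equation}
For $p$ prime, it follows that this closure contains $\prod_{v|p}M(R,k_v)$. By lemma \ref{local} (a), this proves (a).

Under the assumption of (b), the convex cone generated by $\Gamma$ is the whole of $E_R\otimes\R$. Otherwise some non-zero real linear form would be non-negative on $\Gamma$, hence on the elements (\ref{single}) for $p=\infty$, and this contradicts the observation following (\ref{dual}). So for $y\in\Gamma$, the vector $-y$ is a linear combination of elements of $\Gamma$ with non-negative real coefficients. As all these vectors are rational, the coefficients can be taken rational. Then $-ny\in\Gamma$ for some $n\geq1$, and $-y=(n-1)y-ny\in\Gamma$. So $\Gamma$ is a group.

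Let $u$ be as in the statement and let $p$ be a prime. By (a), the subgroup $\Gamma\otimes\Z_{(p)}$ is open, hence closed, for the $p$-adic topology of $E_R$. Since $u$ lies in the closure of $\Gamma$, it belongs to $\Gamma\otimes\Z_{(p)}$. This holds for every $p$, so $u\in\Gamma$.
\end{proof}

\begin{prop}\label{global}
Let $K\subset\Qb$ be a field and let $P\in K[x]$ be monic and separable. Assume that:
\begin{enumerate}
\item[(i)] $\sigma P$ splits over $K_\sigma$ for every $\sigma\in\Sigma_\infty(K)$;
\item[(ii)] $\sigma P$ is balanced over $K_\sigma$ for every prime $p$ and every $\sigma\in\Sigma_p(K)$.
\end{enumerate}
Then every root of $P$ descends to $K$.
\end{prop}

\begin{proof}
Let $k\subset K$ be a number field containing the coefficients of $P$. By lemma \ref{monoid} (a), $\tau_P$ is a rational linear combination of elements $e_b$ with $b\in k$. So $P$ is balanced at all the finite places of $k$, and of its extensions, except possibly those above a fixed finite set of primes. We apply the compactness argument of 2.3 to these primes and to $\infty$. After enlarging $k$ inside $K$, we can assume that $P$ is balanced at all the finite places of $k$ and splits at all the archimedean ones.

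Let $v$ be a place above a prime $p\mid N$. For $n\geq1$, let $U_v\subset k_v^n$ be the set of $(c_1,\dots,c_n)$, with $P(c_j)\neq0$, such that
\begin{equation}\label{divisible}
\tau_P+e_{c_1}+\dots+e_{c_n}\in N\cdot M(P,k_v).
\end{equation}
This set is open, by lemma \ref{local} (a). It is not empty if $n$ is large. Indeed, write $\tau_P=\sum m_be_b$, choose positive integers $n_b\equiv-m_b$ modulo $N\Z_p$, list each $b$ exactly $n_b$ times, and complete the list with very large elements of $k_v$.

Fix a large $n$ with $n+\deg P\equiv0\pmod N$. By weak approximation there are distinct $c_1,\dots,c_n\in k$ which satisfy (\ref{divisible}) for all $v\mid N$. They satisfy it also at the other finite places, since there $N$ is a unit and $P$ is balanced. Set
$$R=P\cdot\prod_{j=1}^n(x-c_j).$$
By (\ref{product}) and lemma \ref{local} (b), the element $2\tau_R/N$ lies in $M(R,k_v)$ for every finite place $v$. By lemma \ref{monoid} (b), there is a polynomial $g=\prod(x-b)^{m_b}$, with $b\in k$, $R(b)\neq0$ and $m_b\geq1$, such that
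$$N g'/g=2\tau_R\quad\text{in }E_R.$$
Since $\Gamma$ is a group, $0$ is a non-empty sum of elements $e_b$. So we can also require $N\deg g\geq2\deg R$.

By (\ref{res}), the form $g^NR^{-2}dx$ has no residues, hence it equals $d\psi$ for some $\psi\in k(x)$. The function $\psi$ has a simple pole at each root of $R$, and a pole of order $N\deg g-2\deg R+1$ at $\infty$. It has index $Nm_b+1$ at each root $b$ of $g$, and it is unramified elsewhere. As $N$ divides $\deg R$, the map $\psi$ is admissible. Its branch points lie in $\PP^1(k)$, and it sends the roots of $P$ to $\infty$.
\end{proof}

\section{A maximal good field.}

The union of a chain of good fields is good. By proposition \ref{rational} and Zorn's lemma, there is a maximal good field $K\subset\Qb$, which we fix. We write $\Sigma_p$ for $\Sigma_p(K)$. By lemma \ref{step}, $K$ has the following property:
\begin{equation}\label{max}
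\text{\it if $K\subset L\subset\Qb$ and every element of the field $L$ descends to $K$, then $L=K$.}
\end{equation}
We are going to show that $K_\sigma=\Qb_p$ for every prime $p$ and every $\sigma\in\Sigma_p$.

\subsection{Odd primes}

{\bf Claim 1:} {\it If $p$ is an odd prime and $\sigma\in\Sigma_p$, then $K_\sigma$ is algebraically closed.}

\begin{proof}
Suppose the contrary. Let $d\geq2$ be the smallest degree of a proper finite extension of any of these fields, as both the odd prime $p$ and $\sigma$ vary. Lemma \ref{prescribe} gives an extension $L$ of $K$ of degree $d$, for which case (a) always holds.

Let $\beta\in L$, with minimal polynomial $P$ over $K$. For $\sigma\in\Sigma_2\cup\Sigma_\infty$ the polynomial $\sigma P$ splits, so for $\sigma\in\Sigma_2$ it is balanced, by lemma \ref{local} (b). Let $\sigma\in\Sigma_p$ with $p$ odd. The derivative of $\sigma P$ has degree less than $d$, so it splits over $K_\sigma$. Then $\tau_{\sigma P}=\frac12\sum e_c$, where $c$ runs over the roots of this derivative with their multiplicities. As $\frac12\in\Z_p$, the polynomial $\sigma P$ is balanced. By proposition \ref{global}, $\beta$ descends to $K$. This contradicts (\ref{max}).
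\end{proof}

\subsection{Auxiliary factors}

{\bf Claim 2:} {\it Let $\beta\in\Qb$, with minimal polynomial $P$ over $K$. Assume that $\sigma P$ splits over $K_\sigma$ for all $\sigma\in\Sigma_\infty$, and that $\sigma P$ divides a polynomial balanced over $K_\sigma$ for all $\sigma\in\Sigma_2$. Then $\beta$ descends to $K$.}

\begin{proof}
By compactness, there are a number field $k\subset K$, with $P\in k[x]$, and for each place $v\mid2$ of $k$ a monic $Q_v\in k_v[x]$, such that $PQ_v$ is balanced over $k_v$. By lemma \ref{local} (b), we can multiply the $Q_v$ by suitable linear factors so that they all have the same degree.

By weak approximation, choose a monic $Q\in k[x]$ which is close to $Q_v$ for all $v\mid2$ and which splits at all the real places of $k$. By lemma \ref{local} (c), $PQ$ is separable and balanced at the places above $2$. At the odd primes it splits over every $K_\sigma$, by claim 1, so it is balanced there too. Hence proposition \ref{global} applies to $PQ$.
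\end{proof}

\subsection{Quadratic extensions at the prime 2}

{\bf Claim 3:} {\it If $\sigma_0\in\Sigma_2$, the field $F=K_{\sigma_0}$ has no quadratic extension.}

\begin{proof}
We first show that each of the polynomials
\begin{equation}\label{list}
x^3-a\quad(a\in F^*),\qquad x^2-(1+4c)\quad\left(c\in F,\ -\tfrac1{12}<\nu(c)<0\right)
\end{equation}
has a root in $F$. Suppose that one of them, say $P_0$, is irreducible, and let $L$ be given by lemma \ref{prescribe}. Let $\beta\in L\setminus K$, with minimal polynomial $P$ over $K$. Since $[L:K]$ is prime, $L=K(\beta)$.

We check the assumptions of claim 2. In case (a) of the lemma, $\sigma P$ splits. In case (b), we have $K_\sigma[x]/(\sigma P)\simeq K_\sigma[x]/(P_1)$, where $P_1$ is again of the form (\ref{list}), over $K_\sigma$. This isomorphism gives a Galois equivariant bijection from the roots of $P_1$ to those of $\sigma P$.
\begin{enumerate}
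\item[(i)] In degree $3$, the bijection is induced by a unique projective transformation, which is therefore defined over $K_\sigma$. The polynomial $P_1$ is balanced, because $\tau_{P_1}=1/x=e_0$. By lemma \ref{moebius}, $\sigma P$ is balanced.
\item[(ii)] In degree $2$, the bijection is induced by a unique affine transformation, which is again defined over $K_\sigma$. By lemmas \ref{quartic} and \ref{moebius}, $\sigma P$ divides a balanced polynomial of degree $4$.
\end{enumerate}
So every element of $L$ descends to $K$, contrary to (\ref{max}). This proves the assertion about (\ref{list}).

It has two consequences. First, $\nu(F^*)$ contains $\Z[1/3]$, so it is dense in $\R$. Secondly,
\begin{equation}\label{squares}
1+4c\ \text{ is a square in $F$ for all $c\in F$ with }\nu(c)>-\tfrac1{12}.
\end{equation}
Only the case $\nu(c)\geq0$ remains to be checked. Choose $c'\in F$ with $-\frac1{12}<\nu(c')<0$. Then $(1+4c)(1+4c')=1+4c''$ with $\nu(c'')=\nu(c')$, so $1+4c$ is a quotient of two squares.

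Now suppose that $\alpha$ is quadratic over $F$, with conjugate $\alpha'$. For $b\in F$ we have $\nu(\alpha-b)=\nu(\alpha'-b)\leq\nu(\alpha-\alpha')$, so $\mu=\sup_{b\in F}\nu(\alpha-b)$ is finite. Set $\varepsilon=1/100$. By density, there are $b_0,\lambda\in F$ with $\mu-\varepsilon<\nu(\lambda)\leq\nu(\alpha-b_0)$. Replacing $\alpha$ by $(\alpha-b_0)/\lambda$, we get $\nu(\alpha)\geq0$ and $\nu(\alpha-b)<\varepsilon$ for all $b\in F$. So the minimal polynomial $T=x^2+c_1x+c_0$ of $\alpha$ has integral coefficients, and
\begin{equation}\label{far}
\nu(T(b))<2\varepsilon\quad\text{for all }b\in F.
\end{equation}
If $\nu(c_1)<3\varepsilon$, set $s=c_1$. Otherwise choose $s\in F$ with $2\varepsilon<\nu(s)<3\varepsilon$. In both cases
$$0\leq\nu(s)<3\varepsilon,\qquad\nu(c_1-s)>2\varepsilon.$$
The polynomial $x^2+sx+c_0$ has discriminant $s^2(1-4c_0/s^2)$, and $\nu(c_0/s^2)>-6\varepsilon>-\frac1{12}$. By (\ref{squares}) it has a root $b\in F$, which is integral. Then $T(b)=(c_1-s)b$ has valuation greater than $2\varepsilon$, contrary to (\ref{far}).
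\end{proof}

\subsection{The remaining extensions at the prime 2}

{\bf Claim 4:} {\it If $\sigma\in\Sigma_2$, then $K_\sigma$ is algebraically closed.}

\begin{proof}
Suppose the contrary, and let $d\geq2$ be the smallest degree of a proper finite extension of any $K_\sigma$ with $\sigma\in\Sigma_2$. Finite Galois groups over algebraic extensions of $\Q_2$ are solvable, see \cite{LocalFields}, ch.~IV. So the Galois closure of an extension of degree $d$ contains an extension whose degree is a prime dividing $d!$. By minimality $d$ is prime, and by claim 3 it is odd.

Let $L$ be an extension of $K$ of degree $d$ given by lemma \ref{prescribe}. Let $\beta\in L\setminus K$, with minimal polynomial $P$, of degree $d$. For $\sigma\in\Sigma_\infty$ the polynomial $\sigma P$ splits. For $\sigma\in\Sigma_2$, by the choice of $d$, it either splits or is irreducible over $K_\sigma$. In the second case, lemma \ref{odd} gives $\tau_{\sigma P}=g'/g$ with $\deg g<d$. Then $g$ splits over $K_\sigma$, so $\tau_{\sigma P}$ is a sum of elements $e_b$. Thus $\sigma P$ is balanced in both cases. By claim 2, $\beta$ descends to $K$, and this contradicts (\ref{max}).
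\end{proof}

\section{The main result.}

\subsection{Admissible functions on a curve}

We need one admissible map from $X$ to the line, with no condition on its branch locus. As in \cite{AP}, where $N=2$, we obtain it by integrating a power of a section of a line bundle. The dimension argument which controls the poles is adapted from \cite{IL}, sec.~2.

\begin{lem}\label{curve}
Let $X$ be a smooth, connected, projective curve over $\Qb$, and let $\theta$ be a theta characteristic, that is, a divisor class with $2\theta=K_X$. There is an admissible map $f\colon X\to\PP^1$ such that $\frac12\dv(df)$ belongs to $\theta$.
\end{lem}

\begin{proof}
Choose distinct points $p_1,\dots,p_r$, with $r\geq1$, such that $N/2$ divides $\deg\theta+r$. Set $D=p_1+\dots+p_r$. The Jacobian of $X$ is divisible, so there is a divisor $B$ such that $\frac N2B-D$ belongs to $\theta$. Let $\omega$ be a rational differential with $\dv(\omega)=NB-2D$.

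For a vector $m=(m_1,\dots,m_r)$ of non-negative integers, set $|m|=\sum m_i$ and
$$V_m=H^0\Big(X,O_X\big(B+\sum m_ip_i\big)\Big)\subset\Qb(X),\qquad Z_m=\{s\in V_m\colon s^N\omega\text{ is exact}\}.$$
For $s\in V_m$, the form $s^N\omega$ is regular on the affine curve $X-D$. So $Z_m$ is a cone, defined in $V_m$ by $h$ homogeneous equations, where $h=\dim H^1_{dR}(X-D)$ does not depend on $m$. By Riemann--Roch, the integers
$$\delta(m)=\dim Z_m-|m|$$
are bounded below.

Let $u_1,\dots,u_r$ be the standard basis of $\Z^r$. The subspace $V_m$ has codimension at most $1$ in $V_{m+u_i}$, and $Z_m=Z_{m+u_i}\cap V_m$. Since these sets are cones, we get $\delta(m+u_i)\leq\delta(m)$. Let $m^0$ be a vector at which $\delta$ is minimal, and take $m=m^0+(1,\dots,1)$. Then $\delta(m-u_i)=\delta(m)$, that is $\dim Z_{m-u_i}<\dim Z_m$, for all $i$. Hence some $s\in Z_m$ lies in none of the spaces $V_{m-u_i}$.

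Write $s^N\omega=df$. At $p_i$ the form $df$ has a pole of order exactly $Nm_i+2$, so $f$ has a pole of order $Nm_i+1$. At every other point $df$ is regular and its order is a multiple of $N$. So $f$ is admissible. Finally, $\frac12\dv(df)=\frac N2\dv(s)+\frac N2B-D$ belongs to $\theta$.
\end{proof}

\subsection{Proof of Theorems 2 and 1.}

Let $K$ be the field of sec.~4. By claims 1 and 4 and lemma \ref{local} (b), condition (ii) of proposition \ref{global} holds for every monic separable polynomial over $K$. So an algebraic number descends to $K$ as soon as its minimal polynomial satisfies condition (i).

Let $\zeta$ be a primitive root of unity of order $N+1\geq3$. The number $\zeta+\zeta^{-1}$ is totally real, so condition (i) holds for the minimal polynomial of every element of $K(\zeta+\zeta^{-1})$. By (\ref{max}), $\zeta+\zeta^{-1}\in K$. Therefore every element of $K(\zeta)\setminus K$ has the form $a+b\zeta$, with $a,b\in K$ and $b\neq0$. It is sent to $1$ by the admissible map
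$$x\mapsto\left(\frac{x-a}b\right)^{N+1},$$
whose branch points are $0$ and $\infty$. By (\ref{max}) again, $\zeta\in K$.

Now $K_\sigma=\C$ for every $\sigma\in\Sigma_\infty$, so condition (i) is always satisfied. Every algebraic number descends to $K$, and (\ref{max}) gives $K=\Qb$. This proves theorem 2.

Let $X$ be as in theorem 1, and let $f\colon X\to\PP^1$ be given by lemma \ref{curve}, for any theta characteristic. Apply theorem 2 to the set $\Br(f)$, and let $\varphi$ be the resulting map. Then $\varphi\circ f$ is admissible and is branched only over $0,1,\infty$. This proves theorem 1. \qed

\medskip
\noindent{\bf Remark:} Unlike in the classical theorem, the map cannot always be defined over a given field of definition $k$ of $X$. If $f\in k(X)$ has odd indices, then $\frac12\dv(df)$ is a divisor defined over $k$. This is impossible, for example, on a conic without $k$-points. For curves of positive even genus, see \cite{Fried}.

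\subsection{Theta characteristics and triangle groups.}

The proof also gives a version of Belyi's theorem for marked spin curves, and a uniformization by triangle groups whose torsion has order prime to $N$.

\begin{teo}
Let $X$ be a smooth, connected, projective curve over $\Qb$ and let $N$ be a positive even integer.
\begin{enumerate}
\item[(i)] For every theta characteristic $\theta$ and every finite set $S\subset X(\Qb)$, there is a Belyi map $F\colon X\to\PP^1$, with all indices congruent to $1$ modulo $N$, such that $F(S)\subset\{0,1,\infty\}$ and $\frac12\dv(dF)$ belongs to $\theta$.
\item[(ii)] The Riemann surface $X(\C)$ is the quotient of the upper half plane by a subgroup of finite index of a cocompact triangle group $\Delta(n,n,n)$, with $n\equiv1\pmod N$.
\end{enumerate}
\end{teo}

\begin{proof}
(i) Take $f$ as in lemma \ref{curve}, take $\varphi$ as in theorem 2 for the set $f(S)\cup\Br(f)$, and put $F=\varphi\circ f$. The indices of $\varphi$ are odd, so $\varphi'$ has even order at every finite point, and it is a square in $\Qb(x)$. Since $dF=\varphi'(f)\,df$, the divisors $\frac12\dv(dF)$ and $\frac12\dv(df)$ are linearly equivalent.

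(ii) Let $n$ be the product of $(N+1)^2$ and of the indices of all the ramification points of $F$. Then $n>3$ and $n\equiv1\pmod N$. The three local monodromies of $F$ have order dividing $n$, so the monodromy representation factors through
$$\Delta(n,n,n)=\langle\gamma_0,\gamma_1,\gamma_\infty\mid\gamma_0^n=\gamma_1^n=\gamma_\infty^n=\gamma_0\gamma_1\gamma_\infty=1\rangle.$$
The stabilizer of a sheet of $F$ is the required subgroup.
\end{proof}

\end{document}
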